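\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\G{\mathbb{G}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\MT{\operatorname{MT}}
\newcommand\mean{\operatorname{mean}}

\begin{document}
\title[Divisor correlations: the full main term]{Correlations of the von Mangoldt and higher divisor functions: the full main term for every shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

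\begin{abstract}
For integers $k,l\ge2$ and every shift $0<|h|\le X^{1-\eps}$, we show that $\sum_{X<n\le2X}d_k(n)d_l(n+h)$ and $\sum_{X<n\le2X}\Lambda(n)d_k(n+h)$ equal their conjectured polynomial main terms, with errors $O(X\log^{-2+\eps}X)$ and $O(X\log^{-1+\eps}X)$ respectively. This confirms every coefficient of both polynomials. Matom\"aki, Radziwi{\l}{\l} and Tao obtained the leading coefficients for almost all shifts. For a fixed shift, recent work gave the leading coefficient in the first problem and the top half of the coefficients in the second. The new ingredient is a Type II estimate that can use prime factors as large as $\exp(\log^{1-\eps}X)$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the correlations
\[
\sum_{X<n\le2X}d_k(n)d_l(n+h)\quad\text{and}\quad\sum_{X<n\le2X}\Lambda(n)d_k(n+h)
\]
of the divisor functions $d_k$ and the von Mangoldt function $\Lambda$. For fixed $h\ne0$ they are expected to equal $XP_{k,l,h}(\log X)$ and $XQ_{k,h}(\log X)$ up to a power-saving error; see \cite{cg} and \cite[Conjecture 1.1]{mrt1}. These polynomials, of degrees $k+l-2$ and $k-1$, come from the circle method. If $c_q$ is the Ramanujan sum and
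\[
p_{k,q}(x):=\frac1{\varphi(q)}\operatorname*{Res}_{s=1}\ x^{s-1}\sum_n\frac{d_k(n)c_q(n)}{n^s},
\]
then
\begin{align*}
XP_{k,l,h}(\log X)&=\sum_{q\ge1}c_q(h)\int_X^{2X}p_{k,q}(x)p_{l,q}(x)\,dx,\\
XQ_{k,h}(\log X)&=\sum_{q\ge1}c_q(h)\frac{\mu(q)}{\varphi(q)}\int_X^{2X}p_{k,q}(x)\,dx.
\end{align*}

Strong results are classical when one of the functions is $d_2$; see \cite{drappeau} and its references. For general $k\ge l\ge2$, Matom\"aki, Radziwi{\l}{\l} and Tao \cite{mrt2} obtained the leading terms for almost all $|h|\le H$ whenever $(\log X)^{10000k\log k}\le H\le X^{1-\eps}$. In \cite{mrt1} they had obtained the whole polynomials for almost all $|h|\le H$ when $H\ge X^{8/33+\eps}$.

Individual shifts have recently become accessible through the dilation graphs of \cite{oai-graph,oai-pd}. For fixed $h$, Walsh \cite{walsh} proved the leading asymptotic for the first sum. He suggested that his strategy should also give uniformity in $h$ and the error $X(\log X)^{\max(k,l)-2+\eps}$. Hu, L\"u, Wang and Wu \cite{hlww} proved the leading asymptotic for the second sum. Hughes \cite[Corollary 6]{hughes} then obtained the error $X(\log X)^{k/2-1+\eps}$ there, which determines the top $\lceil k/2\rceil$ coefficients of $Q_{k,h}$. We determine all the coefficients in both problems.

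\begin{theorem}[Main theorem]\label{main}
Let $k,l\ge2$ be integers and let $0<\eps<1/2$. For $X\ge3$ and every integer $h$ with $0<|h|\le X^{1-\eps}$,
\begin{align*}
\textup{(i)}\qquad\sum_{X<n\le2X}d_k(n)d_l(n+h)&=XP_{k,l,h}(\log X)+O_{k,l,\eps}\Big(\frac{X}{(\log X)^{2-\eps}}\Big),\\
\textup{(ii)}\qquad\sum_{X<n\le2X}\Lambda(n)d_k(n+h)&=XQ_{k,h}(\log X)+O_{k,\eps}\Big(\frac{X}{(\log X)^{1-\eps}}\Big).
\end{align*}
\end{theorem}

Summing over $h$ gives the main theorem of \cite{mrt2} for every $1\le H\le X^{1-\eps}$. The only recent result used in the proof is the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions \cite{oai-qrh}, which enters through Lemma~\ref{qrh}.

We do not reach the conjectured power saving, or even an arbitrary power of $\log X$. Up to the factor $\log^\eps X$, our errors have the size expected (for even $h$) of the terms in which $n$ and $n+h$ are both prime. For those terms our method gives only an upper bound.

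\subsection{Overview of proof}
Call an integer typical if it has $K+1$ suitably placed prime factors below $\exp(\log^{1-\eps}X)$, where $K$ is a large constant. The terms with $n$ and $n+h$ both atypical produce the errors in Theorem~\ref{main}. For the other terms, the main task is to find cancellation in
\[
\sum_r\Big|\sum_a(\alpha*\beta)(ar+h)\Big|^2,
\]
where $a$ is a product of $K+1$ such primes. Opening the square gives a graph on fractions $y=n/m$, along whose edges $\Phi(y)=\alpha(m)\overline{\beta(n)}$ correlates with itself. We attach to $y$ a ``bag'' of auxiliary primes with product $Q$. A step along an edge exchanges some primes of the bag and barely changes $y/Q$.

Earlier work counts long closed walks in this graph by the Chinese remainder theorem, which restricts the primes to be below about $\exp(\sqrt{\log X})$; see \cite[Section 3]{lichtman}. We prove instead a statement about a single step: a walk that has already spread out produces, at its next step, a new prime that is almost equally spread out (Lemma~\ref{hash}). One short walk can be reused many times in this way. After boundedly many rounds we have a walk whose final bag product is nearly equidistributed among integers of size $X^c$.

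The graph is periodic in $y/Q$. Hence, if the desired cancellation fails, $\Phi(Qz)\overline{\Phi(Q'z)}$ correlates with a periodic function of $z$ for a dense set of pairs $Q,Q'$. In Section~\ref{sec:lift} we transport this property to a much larger scale, where Fourier analysis applies. It shows that $\beta$ correlates with some $\chi(n)n^{it}$, which we will have excluded in advance.

\subsection{Acknowledgments}
The graph and the auxiliary primes come from \cite{oai-graph,oai-pd}, as developed in \cite{lww,lichtman,hughes}. Those works build on Helfgott--Radziwi{\l}{\l} \cite{hr} and Pilatte \cite{pilatte}. The division into typical and atypical integers by bands of primes, applied to $n$ and $n+h$ in turn, follows Lichtman \cite{lichtman} and Hughes \cite{hughes}. The reuse of a short walk is in the spirit of pseudorandom generators such as \cite{nz}. The passage to larger scales was suggested by Walsh's pyramids \cite{pyramids}.

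\section{Notation and preliminaries}

We may assume that $\eps$ is small and $X$ is large. It is enough to prove the theorem with $O_{k,l}(\eps)$ in place of $\eps$ in the error terms. Put
\[
L:=\log X,\qquad\theta:=\eps/10,\qquad Z:=\exp(2L^{1-\eps}),\qquad R:=\exp(L^{1/2}).
\]
An integer is \emph{smooth} if all its prime factors are at most $Z$, and \emph{rough} if they all exceed $Z$. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from a real number $x$ to $\Z$, and $(q,h^\infty)$ for the largest divisor of $q$ composed of primes dividing $h$.

The large fixed integer $K$ is chosen last. Implied constants may depend on all fixed parameters, but \emph{an exponent written $O(1)$ never depends on $K$}.

\subsection{Divisor bounds}
A function $F$ is \emph{divisor-bounded} if $F(n)\ll(d_2(n)L)^{O(1)}$. We use Shiu's bound \cite{shiu} for such functions in intervals and progressions. A divisor-bounded function on $[1,3X]$ is \emph{negligible} if its support has size $O_C(XL^{-C})$ for every $C$. Its $\ell^2$ norm is then $O_C(X^{1/2}L^{-C})$. By Rankin's trick, this applies to functions supported on integers whose smooth part exceeds a fixed power of $X$.

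For fixed $C$, Euler products give
\begin{equation}\label{qsum}
\sum_q\frac{(q,h)d_2(q)^C}{q^2}\le L^{o(1)},\qquad
\sum_{q>R}\frac{(q,h)(d_2(q)\log q)^C}{q^2}\ll R^{-1/5}.
\end{equation}
The second bound uses Rankin's trick and $\prod_{p|h}(1+O(p^{-3/4}))\le\exp(O(L^{1/4}))$. Recall also that $|c_q(n)|\le(q,n)$.

The next lemma is a case of \cite[Theorem 3]{henriot}, in which the discriminant factor is $\prod_{p|h}(1+O(1/p))=L^{o(1)}$.

\begin{lemma}\label{henriot}
If $F_1,F_2$ are multiplicative and $0\le F_i\le d_j$ for a fixed $j$, then
\[
\sum_{X<n\le2X}F_1(n)F_2(n+h)\ll XL^{-2+o(1)}\exp\Big(\sum_{p\le X}\frac{F_1(p)+F_2(p)}p\Big).
\]
\end{lemma}

\subsection{Arithmetic progressions}
We need the following case of a theorem of Fouvry and Radziwi{\l}{\l} \cite[Corollary 1.1(i)]{fr}. Arbitrary intervals are obtained from their dyadic ones by addition and subtraction.

\begin{lemma}\label{fr}
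Fix $j,C,\delta>0$. Let $\exp(\log^\delta x)\le P\le x^{1/200}$, and let $\cP$ consist of all but $O(\log x)$ of the primes in $(P,2P]$. Let $F=1_\cP*\gamma$ with $|\gamma|\le d_j$. For any interval $I\subset(x,2x]$ and $1\le|a|\le x^{1-\delta}$,
\[
\sum_{\substack{q\le x^{0.504}\\(q,a)=1}}\Big|\sum_{\substack{n\in I\\n\equiv a\ (q)}}F(n)-\frac1{\varphi(q)}\sum_{\substack{n\in I\\(n,q)=1}}F(n)\Big|\ll\frac x{\log^Cx}.
\]
\end{lemma}

\subsection{Character sums}
In this subsection, $|t|$, $N$ and the modulus $q$ of $\chi$ are at most an arbitrary fixed power of $X$.

\begin{lemma}\label{qrh}
For fixed $W\in C_c^\infty(0,\infty)$ we have
\begin{gather*}
\sum_nW(n/N)\chi(n)n^{it}=1_{\chi=\chi_0}\frac{\varphi(q)}q\int W(u/N)u^{it}\,du+O(N^{9/10}X^{o(1)}),\\
\sum_{n\le N}\mu(n)\chi(n)n^{it}\ll N^{9/10}X^{o(1)}.
\end{gather*}
\end{lemma}
\begin{proof}
By \cite[Theorem 1.1]{oai-qrh}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. Littlewood's argument (Borel--Carath\'eodory and three circles) then gives $L(s,\chi)^{\pm1}\ll_\delta(q(2+|\Im s|))^\delta$ for $\Re s\ge9/10$, away from the pole. Apply Mellin inversion or Perron's formula.
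\end{proof}

\begin{definition}
A divisor-bounded function $\beta$ supported on $n\asymp N$ is \emph{$\sigma$-uniform} if
$\sum_n\beta(dn)\chi(n)n^{it}\ll NX^{-\sigma}$
for all $d\ge1$ and all $\chi,t$ as above.
\end{definition}

Splitting into residue classes, expanding in characters and using Perron's formula, we see that such a $\beta$ satisfies
\begin{equation}\label{unif}
\sum_{n\le u}\beta(n)\chi(n)n^{it}e(cn/q_0)\ll NX^{-\sigma/2}
\qquad(q_0\le X^{\sigma/4},\ c\in\Z,\ u>0).
\end{equation}
We also have the identity
\begin{equation}\label{conv}
(\beta_1*\beta)(dn)=\sum_{d'd''=d}\ \sum_{\substack{n'n''=n\\(n',d'')=1}}\beta_1(d'n')\beta(d''n'').
\end{equation}
It shows that $\beta_1*\beta$ is $\sigma/2$-uniform for any divisor-bounded $\beta_1$ supported on $n\asymp N_1\ll X$.

\section{Reduction to Type I and Type II estimates}

Divide $(X,2X]$ into $\lfloor L^B\rfloor$ equal intervals $I$, where $B$ is a large constant. Define
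\begin{gather*}
F_q(I):=\frac1{|I|\varphi(q)}\sum_{n\in I}F(n)c_q(n),\qquad
\MT_I(F,G):=|I|\sum_{q\le R}c_q(h)F_q(I)G_q(I),\\
E_I(F,G;h):=\sum_{n\in I}F(n)G(n+h)-\MT_I(F,G).
\end{gather*}
Let $\MT$ and $E$ be the sums of these quantities over $I$. The large sieve gives $\sum_{q\le R}\varphi(q)|F_q(I)|^2\ll\|F\|_{\ell^2(I)}^2/|I|$, so
\begin{equation}\label{cont}
E_I(F,G;h)\ll\|F\|_{\ell^2(I)}\|G\|_{\ell^2(I\cup(I+h))}.
\end{equation}
For divisor-bounded functions we also have
\begin{equation}\label{symm}
E(F,G;h)=E(G,F;-h)+O(X^{1-\eps/2}).
\end{equation}

The \emph{bands} are the sets $\cB_i:=\{p:2^{2^i}<p\le2^{2^{i+1}}\}$ with $L^\eps\le2^i\le L^{1-\eps}/2$. The \emph{pattern} $T(n)$ is the set of $i$ such that $n$ has a prime factor in $\cB_i$. We call $n$ \emph{typical} if $T(n)$ contains indices
\begin{equation}\label{indices}
i_0<i_1<\dots<i_K\quad\text{with}\quad2^{i_K-i_0}\le L^\theta.
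\end{equation}
Write $d_k=f_k+g_k$, where $f_k$ is the restriction of $d_k$ to typical integers.

Suppose we are given indices \eqref{indices} and a power of two $P$ with $2^{2^{i_0}}\le P<2^{2^{i_0+1}}$. Let $\cP_0$ be the set of primes in $(P,2P]$ not dividing $h$. For $1\le j\le K$, let $\cP_j$ be the set of primes in $\cB_{i_j}$ not dividing $h$. A function is \emph{marked} if it has the form $1_{\cP_0}*\dots*1_{\cP_K}*\gamma$ with $\gamma$ divisor-bounded.

\begin{definition}
A function $G$ on $[X/2,3X]$ is of \emph{Type I} if
\[
G(n)=\sum_{d|n,\ d\le X^{0.502}}\lambda_dw_d(n)
\]
with $\lambda$ divisor-bounded, $w_d\ll1$ and $w_d'\ll1/X$. It is of \emph{Type II} if $G=\alpha*\beta$, where:
\begin{itemize}
\item $\alpha$ is divisor-bounded and supported on rough $m\in(M,2M]$ coprime to $h$;
\item $\beta$ is $\sigma$-uniform and supported on $n\asymp N$;
\item $MN\asymp X$, $M\ge X^\sigma$ and $N/M\ge X^\sigma$.
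\end{itemize}
Here $\sigma>0$ is a small constant depending only on $k$ and $l$.
\end{definition}

\begin{proposition}[Decomposition]\label{decomp}
Fix $C$. On $[X/2,3X]$, each of $\Lambda,d_l,g_k$ is a sum of $L^{O_C(1)}$ functions of Type I or Type II and a function of $\ell^2$ norm $O(X^{1/2}L^{-C})$.
\end{proposition}

\begin{proposition}[Type I estimate]\label{typeI}
If $F$ is marked and $G$ is of Type I, then $E(F,G;h)\ll XL^{O(1)-B}$, where the $O(1)$ is independent of $B$.
\end{proposition}

\begin{proposition}[Type II estimate]\label{typeII}
Fix $C$, and let $K$ be sufficiently large. Let $\cA\subset(A,2A]$ be any set of products $p_0\dotsm p_K$ with $p_j\in\cP_j$. If $G$ is of Type II, then
\[
\sum_r\Big|\sum_{a\in\cA}G(ar+h)\Big|^2\ll AXL^{-C}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} from Propositions \ref{decomp}--\ref{typeII}]
\emph{Main terms.} Write $c_q(n)=\sum_{e|(n,q)}e\mu(q/e)$. Perron's formula gives, for $q\le R$ and some $c>0$,
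\[
(d_k)_q(I)=\frac1{|I|}\int_Ip_{k,q}(x)\,dx+O(X^{-c}).
\]
For all $q$, both $p_{k,q}(x)$ and $xp_{k,q}'(x)$ are $\ll(d_2(q)\log qx)^{O(1)}/q$. The prime number theorem gives $\varphi(q)\Lambda_q(I)=\mu(q)+O(L^{-B})$ for $q\le R$. By \eqref{qsum}, $\MT(d_k,d_l)$ and $\MT(\Lambda,d_k)$ therefore equal the main terms of the theorem up to $O(XL^{O(1)-B})$.

\emph{Typical integers.} There are at most $L$ patterns. For each typical pattern $T$ choose indices \eqref{indices} in it. If $n$ is divisible neither by the square of a band prime nor by a band prime dividing $h$, then
\[
d_k(n)1_{T(n)=T}=\sum_{\substack{n=p_0\dotsm p_Kr\\p_j\in\cB_{i_j},\ p_j\nmid h}}
\frac{k^{K+1}d_k(r)1_{T(r)\cup\{i_0,\dots,i_K\}=T}}{\prod_j(1+\#\{p\in\cB_{i_j}:p|r\})}.
\]
So $f_k$ is a negligible function plus $O(L^2)$ marked functions, and the same holds for $f_l$.

Let $F$ be marked and $G$ be of Type II. By \eqref{unif}, $\MT(F,G)\ll X^{1-\sigma/5}$. In $\sum_{X<ar\le2X}\gamma(r)G(ar+h)$, split $a=p_0\dotsm p_K$ into intervals of ratio $1+L^{-C'}$. Removing the dependence on $a$ from the condition $X<ar\le2X$ only affects terms with $ar$ within $O(XL^{-C'})$ of an endpoint. These contribute $O(XL^{O(1)-C'/2})$. By Cauchy--Schwarz and Proposition~\ref{typeII}, the rest contributes $O(XL^{O(1)+C'-C/2})$. Thus $E(F,G;h)$ saves any prescribed power of $L$ once $K$ is large.

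Now choose the constant in Proposition~\ref{decomp}, then $B$, then $K$, each sufficiently large. From \eqref{cont}, \eqref{symm} and Proposition~\ref{typeI} we obtain
\[
E(f_k,d_l;h),\quad E(g_k,f_l;h),\quad E(\Lambda,f_k;h)\ \ll\ XL^{-3}.
\]

\emph{Atypical integers.} It remains to bound $E(g_k,g_l;h)$ and $E(\Lambda,g_k;h)$. An atypical pattern has $O(K/\theta)$ elements. Hence $g_k$ is at most a sum of $L^{o(1)}$ multiplicative functions $F=d_k1_{T(\cdot)\subset T}$, each with $\sum_{p\le X}F(p)/p\le2k\eps\log L+O(1)$. Apart from proper prime powers, $\Lambda(n)\le2L\cdot1_{p|n\Rightarrow p>\sqrt X}$ on $(X,2X]$. Lemma~\ref{henriot} now bounds the two correlations by $XL^{-2+O(\eps)}$ and $XL^{-1+O(\eps)}$.

Divisors of atypical integers are atypical, so $g_k(en)\le d_k(e)g_k(n)$. Shiu's bound then gives $(g_k)_q(I)\ll d_2(q)^{O(1)}q^{-1}L^{-1+O(\eps)}$ for $q\le R$. By \eqref{qsum}, $\MT(g_k,g_l)$ and $\MT(\Lambda,g_k)$ satisfy the same two bounds as the correlations. The constants in $O(\eps)$ depend only on $k$ and $l$, so the theorem follows.
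\end{proof}

\section{The decomposition}

Here we prove Proposition~\ref{decomp}. With $U=X^{0.001}$ and $D=X^{0.501}$, Vaughan's identity on $[X/2,3X]$ reads
\[
\Lambda=\mu_{\le D}*\log-\mu_{\le D}*\Lambda_{\le U}*1+\Lambda_{>U}*\mu_{>D}*1.
\]
The first two terms are of Type I. In the third we restrict $\Lambda_{>U}$ to primes not dividing $h$, which is a negligible change, and split all three variables dyadically. Take $\alpha$ to be the piece of $\Lambda$. The piece of $\mu_{>D}$ is uniform by Lemma~\ref{qrh}, so we obtain functions of Type II.

Both $d_l$ and $g_k$ have the form $\vartheta*d_j$ with $j\in\{k,l\}$, where $|\vartheta|\le d_{2j}$ and $\vartheta$ is supported on smooth numbers. This is because typicality depends only on the smooth part. Put $\kappa=10^{-4}/j$. At a negligible cost, truncate $\vartheta$ to $[1,X^\kappa]$. Split $\vartheta$ dyadically, and split each of the $j$ factors $1$ into smooth dyadic pieces $W(\cdot/N_i)$. A term with some $N_i\ge X^{0.499}$ is of Type I.

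In any other term, at least three factors are \emph{long}, meaning that $N_i\ge X^\kappa$. The shortest long factor has length $N_*\ll X^{1/3}$. Let $\beta_0$ be the convolution of the other long factors. Say there are $s$ of them, with total length $N_0\ge X^{0.6}$. Let $w(u)$ be the multiplicative convolution on $(0,\infty)$ of the corresponding functions $W(u/N_i)$. Put $R_0=X^{\kappa/100}$ and
\[
\varrho(q):=q^{-s}\sum_{n_1,\dots,n_s\ (q)}e(n_1\dotsm n_s/q),\qquad
\beta^\sharp(n):=w(n)\sum_{q\le R_0}\varrho(q)c_q(n).
\]
Summing over $n_1$ shows that $0\le\varrho(q)\le d_s(q)/q$. Hence $\beta^\sharp(n)=w(n)\sum_{e|n,\,e\le R_0}\lambda_e$ with $\lambda$ divisor-bounded. Replacing $\beta_0$ by $\beta^\sharp$ therefore gives a function of Type I.

We claim that $\beta^\flat:=\beta_0-\beta^\sharp$ is $\kappa/200$-uniform. For non-principal $\chi$, Lemma~\ref{qrh} and \eqref{conv} handle $\beta_0$ and $\beta^\sharp$ separately. For principal $\chi$, M\"obius inversion reduces us to the sums $\sum_{d|n}\beta^\flat(n)n^{it}$. If $d>R_0$, the trivial bound suffices.

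Let $d\le R_0$. By \eqref{conv} and M\"obius inversion, $1_{d|n_1\dotsm n_s}$ is a sum of $X^{o(1)}$ terms $\pm\prod_i1_{e_i|n_i}$. Its mean value is $d^{-1}\sum_{q|d}\varphi(q)\varrho(q)$, which is also the mean value of $1_{d|n}\sum_{q\le R_0}\varrho(q)c_q(n)$. By Lemma~\ref{qrh}, both $\sum_{d|n}\beta_0(n)n^{it}$ and $\sum_{d|n}\beta^\sharp(n)n^{it}$ equal this mean value times $\int w(u)u^{it}\,du$, up to $O(N_0X^{-\kappa/20})$. This proves the claim.

In the term containing $\beta^\flat$, write the variable of length $N_*$ as $m_0m$, with $m_0$ smooth and $m$ rough. At a negligible cost we may assume that $m_0\le X^{\kappa/2}$ and $(m,h)=1$. Split $m$ dyadically and $m_0$ into intervals $[M_0,M_0(1+L^{-C'}))$. Replace $W(m_0m/N_*)$ by $W(M_0m/N_*)$; the $\ell^2$ error is acceptable for $C'=C+O(1)$. Take $\alpha$ to be the resulting function of $m$, and $\beta$ the convolution of $\beta^\flat$ with all the remaining factors. This gives functions of Type II. \qed

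\section{Type I estimates}

We prove Proposition~\ref{typeI}. On each $I\cup(I+h)$, replace every $w_d$ by its value at one point of $I$. By \eqref{cont} the total cost is $O(XL^{O(1)-B})$. It therefore suffices to show that $E_I(F,G;h)\ll_CXL^{-C}$ when $w_d=1$.

In this case $G_q(I)=\sum_{q|d}\lambda_d/d+O(X^{-1/3})$ for $q\le R$. We also have $F_q(I)\ll(d_2(q)L)^{O(1)}/q$ for $q\le X^{0.502}$. Hence \eqref{qsum} lets us drop the condition $q\le R$:
\[
\MT_I(F,G)=\sum_d\lambda_d\sum_{n\in I}F(n)\,\frac1d\sum_{q|d}\frac{c_q(h)c_q(n)}{\varphi(q)}+O_C(XL^{-C}).
\]
The weight on $F(n)$ is the average of $1_{n\equiv-hv\ (d)}$ over units $v$ modulo $d$. It equals $1_{(n,d)=g}/\varphi(d/g)$, where $g=(d,h)$. So we must bound $\sum_d|\lambda_d\mathcal E(d)|$, where
\[
\mathcal E(d):=\sum_{\substack{n\in I\\n\equiv-h\ (d)}}F(n)-\frac1{\varphi(d/g)}\sum_{\substack{n\in I\\(n,d)=g}}F(n)\ll(d_2(d)L)^{O(1)}\frac Xd.
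\]
By this trivial bound and Cauchy--Schwarz, we may omit $\lambda_d$. By \eqref{qsum} we may omit the $d$ with $g>R$.

Write $F=1_{\cP_0}*\gamma'$. No prime of $\cP_0$ divides $h$, so $F(g\,\cdot)=1_{\cP_0}*\gamma'(g\,\cdot)$. Apply Lemma~\ref{fr} with $x=X/g$, $a=-h/g$ and $q=d/g$. It bounds the contribution of each $g\le R$ by $O_C(d_2(g)^{O(1)}XL^{-C}/g)$. Summing over $g|h$ by \eqref{qsum} finishes the proof. \qed

\section{Type II estimates: spreading a walk}

This section and the next prove Proposition~\ref{typeII}. We may assume that $\cA$ is non-empty and $K\ge3$. Then
\begin{equation}\label{sizes}
2^{L^\eps}\le P\le A<Z,\qquad\log A\ll L^\theta\log P,\qquad\min\cP_K\ge P^4.
\end{equation}

\subsection{The graph}
If $mn=ar+h$ and $g=(r,h)$, then $(n,h)=g$. By Cauchy--Schwarz, the $r$ with a given $g$ contribute
\[
\ll A\sum_{g|n}d_2(n-h)|G(n)|^2\ll(d_2(g)L)^{O(1)}AX/g.
\]
So \eqref{qsum} disposes of $g>R$. For $g\le R$, divide $r$, $n$, $N$ and $h$ by $g$, and replace $\beta$ by $d_2(g)^{-O(1)}\beta(g\,\cdot)1_{(\cdot,h/g)=1}$. After halving $\sigma$, it suffices to prove that
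\begin{equation}\label{goal}
\sum_r\Big|\sum_{a\in\cA}(\alpha*\beta)(ar+h)\Big|^2\le AMNL^{-C},
\end{equation}
where now $MN=X^{1+o(1)}$, $|h|\ll MNX^{-\eps}$, and $\beta$ is supported on integers coprime to $h$. \emph{From now on we suppose that \eqref{goal} fails.}

Put $Y:=N/M\ge X^\sigma$ and
\[
\cX:=\{n/m:\ n\in\Z,\ M<m\le2M,\ m\text{ rough},\ (m,hn)=1\}.
\]
The function $\Phi(n/m):=\alpha(m)\overline{\beta(n)}$ on $\cX$ is supported on $y\asymp Y$. For $y=n/m$, $y'=n'/m'$ in $\cX$ and coprime $a,b\in\cA$, join $(y,b)$ to $(y',a)$ if $b(mn'-h)=a(m'n-h)$. Equivalently,
\begin{equation}\label{edge}
\frac{y'}a-\frac yb=\frac{h(b-a)}{abmm'}.
\end{equation}
This relation is symmetric, and it is invariant under $(y,y')\mapsto(y+b,y'+a)$.

Open the square in \eqref{goal}. Each $a$ shares a factor with $O(A/P)$ values of $b$, so these pairs contribute $O(AMNL^{O(1)}/P)$. For coprime $a,b$, eliminating $r$ from $mn'=ar+h$ and $m'n=br+h$ gives \eqref{edge}. The conditions $(m,n)=(m',n')=1$ hold automatically, since a common prime would exceed $Z$ and divide $b-a$. Therefore
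\begin{equation}\label{edgesum}
\Big|\sum_{(y,b)\sim(y',a)}\Phi(y)\overline{\Phi(y')}\Big|\gg AMNL^{-C}.
\end{equation}

For $y=n/m\in\cX$, define $m^*,n^*$ by $m^*n-mn^*=h$ and $m<m^*\le2m$. The pair $(m,m^*)\in[1,4M]^2$ determines, and is determined by, $y$ modulo $1$. Let $\xi_y(a)$ be the residue $m^*/m$ modulo $a$. When $(n,b)=1$, let $\eta_y(b)$ be the residue $n^*/n$ modulo $b$.

\begin{lemma}\label{match}
If $(y,b)\sim(y',a)$, then $y'$ is determined by $y,a,b$, the residue $\eta_y(b)$ is defined, and
\[
\Big\|\frac{\xi_y(a)}a-\frac{\eta_y(b)}b\Big\|\le\frac6A.
\]
If $b\in\cA$ and $(Q,b)=1$, then $\eta_{y+jQ}(b)$ takes each value at most once as $j$ runs modulo $b$.
\end{lemma}
\begin{proof}
Since $b|m'n-h$, we have $(n,b)=1$. The edge equation gives
\[
(am',bn')=(a-b)(m^*,n^*)+i(m,n)
\]
for an integer $i$ with $|i|\le6A$. Thus $i\equiv b\xi_y(a)\ (a)$ and $i\equiv-a\eta_y(b)\ (b)$. These congruences determine $i$, and they give $i/(ab)\equiv\xi_y(a)/a-\eta_y(b)/b$ modulo $1$.

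Adding $jQ$ to $y$ adds $jQ(m,m^*)$ to $(n,n^*)$. The vectors obtained from $j$ and $j'$ have determinant $\pm(j-j')Qh$, which proves the last claim.
\end{proof}

By the lemma, for each $b\in\cA$,
\[
\sum_{y\in\cX/b\Z}\deg(y,b)^2\ll\sum_{\eta\ (b)}\ \sum_{a_1,a_2\in\cA}\frac{M^2}{[a_1,a_2]}\ll bM^2L.
\]
Delete all edges having an endpoint of degree greater than $D$, and let $v(y,b)$ count the deleted edges at $(y,b)$. Summing over $b\in\cA$ and $|y|\ll Y$, we have $\sum v\ll AMNL/D$ and $\sum v^2\ll AMNL$. By H\"older's inequality, the sum in \eqref{edgesum} changes by at most
\[
\sum|\Phi|^2v\le\Big(\sum|\Phi|^8\Big)^{1/4}\Big(\sum v\Big)^{1/2}\Big(\sum v^2\Big)^{1/4}\ll AMNL^{O(1)}D^{-1/2}.
\]
So for a suitable $D=L^{O(1)}$ we may assume that all degrees are at most $D$. The bound \eqref{edgesum}, the symmetry and the invariance are preserved.

\subsection{Bags and walks}
Give each $\cP_j$ the probability measure proportional to $1/p$. A \emph{bag} $(\Omega,\pi)$ is a finite product of these spaces, and its factors are \emph{slots}. Let $Q(\omega)$ be the product of the entries of $\omega\in\Omega$.

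A \emph{state} is a pair $s=(y,\omega)\in\cX\times\Omega$. We give it mass $\pi(\omega)/(MN)$, and norms, inner products and adjoints refer to this measure. Put $Q(s)=Q(\omega)$ and $z(s)=y/Q(s)$. Functions extend to larger bags by ignoring the new slots, and matrices extend by leaving the new slots unchanged.

The \emph{shift} is the map $(y,\omega)\mapsto(y+Q(\omega),\omega)$. For a shift-invariant function $F$ put
\[
\E F:=\sum_\omega\frac{\pi(\omega)}{M^2Q(\omega)}\sum_{y\in\cX/Q(\omega)\Z}F(y,\omega).
\]
Note that $\E1\ll1$.

A \emph{register} $\mathbf r$ consists of $K+1$ slots, one of each type. We identify its content with the product $b$ of its entries. This content has probability $1/(Vb)$, where $1/L\ll V\le1$. Suppose that $s=(y,\omega)$ and $s'=(y',\omega')$ have contents $b$ and $a$ in $\mathbf r$, agree in the other slots, and satisfy $(y,b)\sim(y',a)$. Then we put $U_{\mathbf r}(s,s'):=b/(4AD)$. All other entries of $U_{\mathbf r}$ are zero. The matrix $U_{\mathbf r}$ is self-adjoint and its row sums are at most $1/2$.

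Averaging $U_{\mathbf r}$ over $\mathbf r$, that is, compressing it to functions independent of $\mathbf r$, gives a self-adjoint operator $\mathsf T$ on $\cX$. It contracts every $L^p$ norm. We shall often use the following rule:
\begin{quote}
in $\langle\cK_1\dotsm\cK_nf,g\rangle$, if some slots are used by only one $\cK_i$ and not by $f$ or $g$, then $\cK_i$ may be replaced by its average over those slots.
\end{quote}
Divide $\Phi$ by $L^{O(1)}$ so that $\|\Phi\|_2,\|\Phi\|_4\le1$, and put $\Psi:=\mathsf T\Phi$. Then $\Psi$ is supported on $|y|\ll Y$ and $\|\Psi\|_2,\|\Psi\|_4\le1$. By \eqref{edgesum},
\begin{equation}\label{start}
\|\Psi\|_2\ge L^{-B_0},\qquad\text{with $B_0$ independent of $K$.}
\end{equation}

A \emph{walk of length $\ell$} is a non-negative matrix $\cK$ on states with two properties. It is invariant under shifting both arguments, and it is bounded entrywise by a convex combination of products of at most $\ell$ matrices $U_{\mathbf r}$. Products and adjoints of walks are walks, and a walk has row sums at most $1$. One step changes $Q$ by a factor of at most $2$ and has row sums at most $1/2$, so
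\begin{equation}\label{stationary}
\E\,\cK F\le\E F\qquad\text{for shift-invariant }F\ge0.
\end{equation}
By \eqref{edge}, if $\cK(s,s')\ne0$ then
\begin{equation}\label{local}
z(s)\equiv z(s')\pmod h,\qquad|z(s)-z(s')|\le\frac{\ell|h|}{M^2\min_\omega Q(\omega)}.
\end{equation}
The congruence makes sense because all denominators are coprime to $h$.

A walk is \emph{$\tau$-spread} if $\sum_{s':\,Q(s')=Q'}\cK(s,s')\le\tau$ for all $s$ and $Q'$. It is \emph{small} if its length and all the $Q(\omega)$ are at most $Z_1:=\exp(L^{1-5\theta})$.

\subsection{One step produces a well-distributed prime}

\begin{lemma}\label{hash}
Fix $\rho>0$. Let $\cK$ be a small $\tau$-spread walk, and adjoin a new register $\mathbf r$ to its bag. Let $w(s,p)$ be the sum of $(\cK U_{\mathbf r})(s,s')$ over those $s'$ having the entry $p$ in the $\cP_0$-slot of $\mathbf r$. Then
\[
\E\sum_pw(\cdot,p)^2\ll\tau+P^{\rho-1}.
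\]
\end{lemma}

\begin{proof}
\emph{Step 1: pairs of endpoints.} Let $b$ be the content of $\mathbf r$, and let $s$ be the state in the old bag. The sum $\sum_pw^2$ equals
\[
\sum_{s_1,s_2}\cK(s,s_1)\cK(s,s_2)\,c(y_1,y_2,b).
\]
Here $c\le1$ is the total weight of pairs of edges $(y_i,b)\sim(y_i',a_i)$ for which $a_1$ and $a_2$ have the same prime from $\cP_0$. Write $y_i=n_i/m_i$ and $Q_i=Q(s_i)$.

The terms with $Q_1=Q_2$ contribute $O(\tau)$. By \eqref{stationary}, those with some $(n_ib,Q_i)>1$ contribute $O(L^2/P)$ to the mean. In the remaining terms $z(s_1)\ne z(s_2)$, because $Q_i$ is the smooth part of the denominator of $z(s_i)$. Put
\[
\mathsf g_i:=\begin{pmatrix}Q_im_i&Q_im_i^*\\n_i&n_i^*\end{pmatrix},\qquad S:=Q_1\mathsf g_1^{-1}\mathsf g_2.
\]
We have $\det\mathsf g_i=-hQ_i$. So each entry of $S$ is $\pm1/h$ times the determinant of a column of $\mathsf g_1$ and a column of $\mathsf g_2$. Both columns of $\mathsf g_i$ have slope congruent to $z(s_i)$ modulo $h$ and within $|h|/M^2$ of $z(s_i)$. By \eqref{local}, $S$ is an integer matrix with
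\begin{equation}\label{matrix}
|S_{ij}|\le Z_1^4,\qquad\det S=Q_1Q_2,\qquad S_{21}\ne0.
\end{equation}
The two rows of the identity $\mathsf g_1S=Q_1\mathsf g_2$ give
\[
(m_2,m_2^*)=\frac{(m_1,m_1^*)S}{Q_2},\qquad\eta_{y_2}(b)=S(\eta_{y_1}(b)),\quad\text{where }S(\eta):=\frac{S_{12}+S_{22}\eta}{S_{11}+S_{21}\eta}.
\]

Fix $S$ and $Q_2$. We regard $\xi_i(a)=m_i^*/m_i\bmod a$ as a function of $(m_1,m_1^*)$ for both $i=1,2$. Let $\cN(m_1,m_1^*)$ count the tuples $(b,\eta,a_1,a_2)$ such that $b,a_1,a_2\in\cA$, $(b,\det S)=1$, $\eta$ is a residue modulo $b$, the numbers $a_1,a_2$ have the same prime $p\in\cP_0$, and
\begin{equation}\label{event}
\Big\|\frac{\xi_1(a_1)}{a_1}-\frac\eta b\Big\|\le\frac6A,\qquad
\Big\|\frac{\xi_2(a_2)}{a_2}-\frac{S(\eta)}b\Big\|\le\frac6A.
\end{equation}
A tuple is not counted if any of these quantities is undefined.

Shifting $s,s_1,s_2$ simultaneously preserves $S$, $m_1$, $m_1^*$ and the coprimality conditions. By Lemma~\ref{match}, the average of $c$ over $b$, and over $b$ consecutive shifts, is $O(L\cN/A^2)$. By \eqref{stationary}, it now suffices to prove the following. For all but $O(M^2/P)$ pairs $(m_1,m_1^*)\in[1,4M]^2$, we have
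\begin{equation}\label{Nbound}
\cN\ll L^{2K}A^2P^{\rho/2-1}
\end{equation}
for each of the at most $Z_1^{18}$ choices of $(S,Q_2)$.

\emph{Step 2: a conditional expectation.} Let $(m_1,m_1^*)$ be Haar-random in $\prod_q\Z_q^2$, with $q$ running over primes. Let $\mathcal S$ be a set of at most $L$ primes containing those that divide $\det S$. We claim that, conditionally on any values of the components at $\mathcal S$, the expectation of $\cN$ is at most
\[
\cN_0:=C_KL^{2K}A^2/P.
\]

Fix $a_1,a_2$ with common prime $p$, and condition also on the component at $p$. Let $f(a_1,a_2)$ be the product of the primes dividing $a_1a_2$ that lie outside $\mathcal S\cup\{p\}$. Given $(b,\eta)$, the event \eqref{event} leaves $O(1)$ values for each $\xi_i(a_i)$. Its probability is therefore $O(1/f(a_1,a_2))$. Multiplying \eqref{event} by $a_i/p$ shows that the probability is zero unless
\begin{equation}\label{consistent}
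\Big\|\frac{\xi_1(p)}p-\frac{(a_1/p)\eta}b\Big\|\le\frac{12}P,\qquad
\Big\|\frac{\xi_2(p)}p-\frac{(a_2/p)S(\eta)}b\Big\|\le\frac{12}P.
\end{equation}
Here $\xi_1(p)$ and $\xi_2(p)$ are fixed by the conditioning. Using Fej\'er kernels, the number of $\eta$ satisfying \eqref{consistent} is
\[
\ll\frac1{P^2}\sum_{|j_1|,|j_2|\le P}\Big|\sum_{\eta\ (b)}e\Big(\frac{j_1(a_1/p)\eta+j_2(a_2/p)S(\eta)}b\Big)\Big|.
\]

Let $q\ge P^4$ be the prime of $b$ in $\cP_K$. Suppose that $q\nmid S_{21}a_1a_2$ and $(j_1,j_2)\ne(0,0)$. Then the factor at $q$ of the inner sum is, up to a phase, a Kloosterman or Ramanujan sum. By Weil's bound it has size at most $2\sqrt q$. So for such $b$ there are $O(A/P^2)$ values of $\eta$. There are only $O(LA/P^4)$ other $b$. In all, $O(A^2/P^2)$ pairs $(b,\eta)$ satisfy \eqref{consistent}.

For a given $p$, summing band by band gives
\[
\sum_{a_1,a_2}\frac1{f(a_1,a_2)}\le\big((|\mathcal S|+1)^2+1\big)^K\ll L^{2K}.
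\]
Summing over $p$ proves the claim.

\emph{Step 3: a high moment.} Let $r=\lfloor\log M/(4\log2A)\rfloor\ll L^{1-\eps}$. Expand $\cN^r$ as a sum of products of $r$ events \eqref{event}. The first $r-1$ events depend only on the components at the primes dividing $\det S$ and at $O(Kr)$ further primes. That is fewer than $L$ primes in all. So Step 2 and induction bound the expectation of $\cN^r$ by $\cN_0^r$.

Each product of events is periodic in $(m_1,m_1^*)$, with a period at most $Z_1(2A)^{2r}\le M$. Hence $\sum_{m_1,m_1^*\le4M}\cN^r\ll M^2\cN_0^r$. It follows that $\cN>P^{\rho/2}\cN_0$ for only $O(M^2P^{-\rho r/2})$ pairs. By \eqref{sizes} we have $r\log P\gg L^{1-\theta}$, while $\log(Z_1^{18}P)\ll L^{1-5\theta}$. A union bound gives \eqref{Nbound}.
\end{proof}

\subsection{Amplification}
Let $\mathrm H(u,\rho)$ be the statement that there are small $e^{-u}$-spread walks $\cK_1,\cK_2$ on a common bag with
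\[
|\langle\cK_1\mathsf T\cK_2^*\Psi,\Psi\rangle|\ge e^{-\rho u}.
\]

\begin{lemma}\label{amplify}
Fix $0<\rho\le1/12$. Suppose that $2\rho^{-1}\log L\le u\le\log P$ and that $\mathrm H(u,\rho)$ holds with walks of length $\ell$. Let $\nu\ge1$ be an integer with $P^{2\nu}\le X^{1/2}$. After adjoining $2\nu$ slots of type $\cP_0$ and $K$ other slots, there is a walk $\cW$ of length $O(\nu\ell)$ such that
\[
\langle\cW\Psi,\Psi\rangle\ge e^{-3\nu\rho u}.
\]
Moreover, for new registers $\mathbf r',\mathbf r''$, the walks $\cW$, $\cW U_{\mathbf r'}$ and $U_{\mathbf r''}\cW U_{\mathbf r'}$ are $e^{-2\nu(1-6\rho)u}$-spread.
\end{lemma}

\begin{proof}
Put $\delta=e^{-\rho u}\le L^{-2}$ and $\tau'=C_1\delta^{-5}e^{-u}$, with $C_1$ a large constant. Adjoin a register $\mathbf r$, and write $p(s)$ for the entry in its $\cP_0$-slot. The walk $\cR=\cK_1U_{\mathbf r}\cK_2^*$ satisfies $|\langle\cR\Psi,\Psi\rangle|\ge\delta$. Let $w_1,w_2$ be the functions of Lemma~\ref{hash} for $\cK_1,\cK_2$.

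Delete the entries $\cR(s,s')$ with $w_1(s,p(s'))>\tau'$. The deleted row sums $v(s)$ are at most $1$ and at most $\sum_pw_1(s,p)^2/\tau'$. Lemma~\ref{hash} gives $\E v\ll\delta^4/C_1$. Since $Q(\omega)\le Y$, Cauchy--Schwarz shows that the inner product changes by at most
\[
\|v^{1/2}\Psi\|_2\|\Psi\|_2\ll(\E v)^{1/4}\|\Psi\|_4\ll\delta C_1^{-1/4}.
\]
Similarly, working with the adjoint, delete the entries with $w_2(s',p(s))>\tau'$. We now have $|\langle\cR\Psi,\Psi\rangle|\ge\delta/2$. Moreover, from every starting state, each of $\cR$ and $\cR^*$ gives weight at most $\tau'$ to any prescribed final entry in the $\cP_0$-slot of $\mathbf r$.

Replace that slot by $2\nu$ copies, keeping only one copy of every other slot. Let $\cR_i$ be $\cR$ using the $i$th copy, and put
\[
\cW:=\cR_1\cR_2^*\cR_3\cR_4^*\dotsm\cR_{2\nu-1}\cR_{2\nu}^*.
\]
Let $\overline\cR$ be the average of $\cR$ over the slot in question. By Jensen's inequality for the spectral measure,
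\[
\langle\cW\Psi,\Psi\rangle=\langle(\overline\cR\,\overline\cR^*)^\nu\Psi,\Psi\rangle\ge\|\overline\cR^*\Psi\|_2^{2\nu}\ge(\delta/2)^{2\nu}\ge\delta^{3\nu}.
\]

Each copy is changed by only one factor. So in each of the three walks in the statement, prescribed final entries in the $2\nu$ copies have weight at most $(\tau')^{2\nu}$. A given value of $Q(s')$ has at most $L$ distinct prime factors, and so allows at most $L^{2\nu}$ such prescriptions. Finally, $L\tau'\le e^{-(1-6\rho)u}$.
\end{proof}

To start the iteration, let $J=\lceil L^\theta\rceil$. Take a register $\mathbf r$ and two further arrays of slots, each with $J$ slots of every type. Let $\mathcal U_i$ be the average of $U_{\mathbf r'}$ over the $J^{K+1}$ registers $\mathbf r'$ inside the $i$th array. Put $\cK_1=\mathcal U_1$ and $\cK_2=U_{\mathbf r}\mathcal U_2$. By \eqref{start} and Jensen's inequality,
\[
\langle\cK_1\mathsf T\cK_2^*\Psi,\Psi\rangle=\|\mathsf T^3\Phi\|_2^2\ge L^{-6B_0}.
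\]
Delete the rows of $\cK_1$ and $\cK_2$ in which an array has a repeated entry. This changes the inner product by $O((J^2L/P)^{1/2})$. In a step of $\mathcal U_i$, the ratio $Q(s')/Q(s)=a/b$ determines $b$, and hence the register used. So both walks are $J^{-K-1}$-spread. Thus $\mathrm H(u_0,\rho_0)$ holds with
\[
u_0=\theta K\log L,\qquad\rho_0=\frac{6B_0+2}{\theta K}.
\]
This is where we use that $K$ is large.

In Lemma~\ref{amplify} we have $\langle\cW\Psi,\Psi\rangle=\langle\Phi,\mathsf T\cW^*\Psi\rangle$. Therefore
\[
\langle\cW U_{\mathbf r'}\mathsf T\cW^*\Psi,\Psi\rangle=\|\mathsf T\cW^*\Psi\|_2^2\ge e^{-6\nu\rho u}.
\]
For $u\le u'\le L^\theta u$, take $\nu=\lceil u'/u\rceil$. Then $\mathrm H(u,\rho)$ implies $\mathrm H(u',12\rho)$, provided the new walks are small. We apply this $\lceil1/\theta\rceil$ times. Throughout, the bags have $O(L^\theta)$ slots and the walks have length $L^{O(1)}$, so they are indeed small. We arrive at $\mathrm H(\log P,\rho)$ with $\rho=12^{\lceil1/\theta\rceil}\rho_0$. By choosing $K$ large, we can make $\rho$ as small as we wish in terms of $\sigma$.

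From now on, $F\gtrsim G$ and $G\lesssim F$ both mean $F\ge X^{-O_\sigma(\rho)}G$. This notation absorbs factors $X^{o(1)}$.

Apply Lemma~\ref{amplify} once more, with $\nu=\lfloor\sigma L/(20\log P)\rfloor$. Put
\[
Q_0:=P^{2\nu}=X^{\sigma/10+o(1)},\qquad\cK:=U_{\mathbf r''}\cW U_{\mathbf r'}.
\]
Then $\langle\cK\Phi,\Phi\rangle=\langle\cW\Psi,\Psi\rangle\gtrsim1$, and $\cK$ is $Q_0^{6\rho-1}$-spread. The bag has $O(L^{1-\eps})$ slots. Hence all bag products lie in $[Q_0,Q_0X^{o(1)}]$, and each value has probability at most $X^{o(1)}/Q_0$.

Expand the inner product and collect the terms related by the shift. We obtain
\begin{equation}\label{dense}
\sum_{Q,Q'}\ \sum_{y\in\cX/Q\Z}\ \sum_{y'}\Big|\sum_{j\in\Z}\Phi(y+jQ)\overline{\Phi(y'+jQ')}\Big|\gtrsim MNQ_0^2.
\end{equation}
Here $Q,Q'\in[Q_0,Q_0X^{o(1)}]$ are coprime to $h$. By \eqref{local}, $y'\in\cX$ is congruent to $yQ'/Q$ modulo $h$ and lies within $X^{o(1)}|h|/M^2$ of it.

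\section{Type II estimates: passing to larger scales}\label{sec:lift}

It remains to show that \eqref{dense} contradicts the uniformity of $\beta$.

\subsection{Coherent functions}
Let $\G:=\R\times\Z/h\Z$, with Lebesgue measure times the uniform probability measure. Rationals with denominator coprime to $h$ are embedded diagonally in this ring. A function has \emph{period} $q$ if it is invariant under adding the integer $q$. Its mean is then its average over any set $[x,x+q)\times\Z/h\Z$.

A measurable function on $\G$ has \emph{scale} $Y'$ if it is bounded by $1$ and supported on points whose first coordinate is $\asymp Y'$ and whose second coordinate is a unit. Write
\[
\E_Q:=\frac1{Q_0}\sum_{\substack{Q_0<Q\le2Q_0\\(Q,h)=1}}.
\]
We call a function $\Theta$ of scale $Y'$ \emph{$d$-coherent} if
\[
\E_{Q,Q'}\int_{\G/d\Z}\Big|\sum_{j\in\Z}\Theta(Q(z+dj))\overline{\Theta(Q'(z+dj))}\Big|\,dz\gtrsim\frac{Y'}{Q_0}.
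\]

Let $\Delta:=|h|/(10M^2)\ll YX^{-\eps}$. Distinct points of $\cX$ that are congruent modulo $h$ are more than $2\Delta$ apart. Fix a smooth $\psi\colon\R\to[0,1]$, supported on $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Divide $\Phi$ by $X^{o(1)}$ so that $|\Phi|\le1$. Define a function of scale $Y$ by
\[
\Theta(y+(u,0)):=\Phi(y)\psi(u/\Delta)\qquad(y\in\cX,\ |u|\le\Delta),
\]
with $\Theta=0$ elsewhere.

By the pigeonhole principle, we may assume in \eqref{dense} that $|y'-yQ'/Q-u_0|\le\Delta/4$ for a fixed real $u_0$. Then $y'$ is determined by $y,Q,Q'$. After changing the integer $Q_0$ by a factor $X^{o(1)}$, we may also assume that $Q_0<Q\le2Q_0$. Integrating over the points $z=y/Q+(u,0)$ with $|u|\le\Delta/(4\max(Q,Q'))$ gives
\[
\sum_{Q,Q'}\int_{\G/\Z}\Big|\sum_j\Theta(Q(z+j))\overline{\Theta(Q'(z+j)+(u_0,0))}\Big|\,dz\gtrsim YQ_0.
\]
Apply Cauchy--Schwarz, open the square, and bound the sum over $Q'$ trivially. Only $O(Y/Q_0)$ values of $j$ occur, so a second application of Cauchy--Schwarz gives
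\[
\int_{\G/\Z}\sum_{j,j'}\Big|\sum_Q\Theta(Q(z+j))\overline{\Theta(Q(z+j'))}\Big|^2dz\gtrsim Y^2.
\]
Opening this square and summing over $j,j'$ first shows that $\Theta$ is $1$-coherent.

\begin{lemma}[Lifting]\label{lift}
Let $\Theta_1$ be $d$-coherent of scale $Y'\ge Y$, where $d\lesssim1$. Then there are a multiple $d'\lesssim1$ of $d$, and functions $\phi_Q$ of period $d'$ with $|\phi_Q|\le1$, such that
\[
\Theta_2(y):=\E_Q\,\Theta_1(y/Q)\phi_Q(y/Q)
\]
satisfies $\int|\Theta_2|^2\gtrsim Y'Q_0$ and is $d'$-coherent of scale $Y'Q_0$.
\end{lemma}

\begin{proof}
Put $t_Q(y)=\Theta_1(y/Q)$ and
\[
\kappa_{Q,Q'}(y):=\frac{dQQ'}{Y'Q_0}\sum_j(t_Q\overline{t_{Q'}})(y+djQQ')\ll1.
\]
For every bounded $F$ of period $dQQ'$,
\begin{equation}\label{unfold}
\frac1{Y'Q_0}\int_\G t_Q\overline{t_{Q'}}F=\mean(\kappa_{Q,Q'}F).
\end{equation}
After the substitution $y=QQ'z$, coherence says that $\E_{Q,Q'}\mean|\kappa_{Q,Q'}|\gtrsim1$. By Cauchy--Schwarz and \eqref{unfold},
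\[
\int\E_{Q,Q'}\,t_Q\overline{t_{Q'}}\,\overline{\kappa_{Q,Q'}}\gtrsim Y'Q_0.
\]
For each $y$, remove $t_Q$ and $t_{Q'}$ by two applications of Cauchy--Schwarz. H\"older's inequality then gives
\[
\int_{y\asymp Y'Q_0}\E_{Q,Q',Q_3,Q_4}\,\kappa_{Q,Q'}\overline{\kappa_{Q,Q_4}}\,\overline{\kappa_{Q_3,Q'}}\kappa_{Q_3,Q_4}\gtrsim Y'Q_0.
\]
Each product has a period $O(dQ_0^4)$, and $Y'\ge Q_0^5$. So we may replace its average by its mean, with error $O(1/Q_0)$.

Fix suitable $Q_3,Q_4$, and put $q=Q_3Q_4$. We obtain functions $u_Q,v_Q$ of period $dqQ$, bounded by $1$, with
\begin{equation}\label{uv}
\big|\E_{Q,Q'}\mean(\kappa_{Q,Q'}u_Qv_{Q'})\big|\gtrsim1.
\end{equation}

We now remove $q$ from these periods. The $Q$ with $(Q,q^\infty)>H$ have mass
\begin{equation}\label{gtail}
\ll\sum_{g|q^\infty,\ g>H}\frac1g\ll H^{-1/2}X^{o(1)}.
\end{equation}
By the pigeonhole principle we may therefore find $g,g'\lesssim1$ and assume that $u_Q=0$ unless $(Q,q^\infty)=g$, and $v_{Q'}=0$ unless $(Q',q^\infty)=g'$.

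Write $y=y_0+dn$ with $y_0\in[0,d)\times\Z/h\Z$ and $n\in\Z$. Let $n_0$ be the least non-negative residue of $n$ modulo $gg'$. For $i$ modulo $q$, define $u_Q^i(y):=u_Q(y_0+d\tilde n)$, where
\[
\tilde n\equiv n\pmod{Q/g},\qquad\tilde n\equiv n_0+gg'i\pmod{gg'q}.
\]
Define $v_{Q'}^i$ in the same way, with $Q'/g'$ in place of $Q/g$. The function $\kappa_{Q,Q'}$ depends on $n$ only modulo $gg'$ and modulo $QQ'/(gg')$. So, by the Chinese remainder theorem, $\mean(\kappa_{Q,Q'}u_Qv_{Q'})$ is the average over $i$ of $\mean(\kappa_{Q,Q'}u_Q^iv_{Q'}^i)$. Hence \eqref{uv} holds with $u^i,v^i$ for some $i$.

The product $u_Q^iv_{Q'}^i$ has period $dQQ'$. By \eqref{unfold} and Cauchy--Schwarz,
\[
\int|\E_Q\,t_Qu_Q^i|^2\gtrsim Y'Q_0.
\]
The function $\phi_Q(z):=u_Q^i(Qz)$ has period $d':=dgg'$. This proves the first assertion.

Finally, $\int|\Theta_2|^2=\E_Q\,Q\int\overline{\Theta_2(Qz)}\Theta_1(z)\phi_Q(z)\,dz$. Cauchy--Schwarz gives
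\[
\int\Big|\E_Q\frac Q{Q_0}\overline{\Theta_2(Qz)}\phi_Q(z)\Big|^2dz\gtrsim Y'.
\]
Open the square and fold the integral modulo $d'$. This shows that $\Theta_2$ is $d'$-coherent.
\end{proof}

\subsection{Finding a character}
Starting from $\Theta$, apply Lemma~\ref{lift} $n_*=\lceil101/\sigma\rceil$ times. Put $Q_*:=Q_0^{n_*}\ge X^{10}$ and $W:=YQ_*$. We obtain $d\lesssim1$ and
\[
\int_\G\big|\E_{Q_1,\dots,Q_{n_*}}\Theta(y/Q)\phi_{Q_1,\dots,Q_{n_*}}(y/Q)\big|^2dy\gtrsim W,
\]
where $Q=Q_1\dotsm Q_{n_*}$, and each $\phi$ has period $d$ and is bounded by $1$.

The cosets $(u,0)+\Z$ with $0\le u<|h|$ partition $\G$, and the measure on them is $du/|h|$. Restrict to a suitable coset. Removing $u$ from the argument of $\Theta$ changes its value by $O(M^2/Q_*)$. So there is a function on the integers
\begin{equation}\label{Xi}
\Xi(w)=\E_{Q_1,\dots,Q_{n_*}}\Theta(w/Q)\phi'_{Q_1,\dots,Q_{n_*}}(w)\quad\text{with}\quad\sum_w|\Xi(w)|^2\gtrsim W.
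\end{equation}
Here each $\phi'$ has period $dQ$ and is bounded by $1$. The function $\Xi$ is bounded by $1$ and supported on $w\asymp W$ coprime to $h$.

Expand one factor of $|\Xi|^2$ by \eqref{Xi}. By Cauchy--Schwarz and the divisor bound,
\[
\sum_{\substack{Q\ge1\\(Q,h)=1}}\ \sum_{c\ (dQ)}\Big|\sum_{w\equiv c\ (dQ)}\Xi(w)\overline{\Theta(w/Q)}\Big|^2\gtrsim W^2.
\]
We have used positivity to include all $Q$; only $Q\asymp Q_*$ contribute. Opening the square gives $\sum_{|q|\ll Y}|\Sigma_q|\gtrsim W^2$, where
\[
\Sigma_q:=\sum_{w,Q}\Xi(w)\overline{\Xi(w+qQ)}\,\overline{\Theta(w/Q)}\Theta(w/Q+q)\ll W^2/Y.
\]
We use this trivial bound, the identity $\Sigma_{-q}=\overline{\Sigma_q}$, and \eqref{gtail} with $h$ in place of $q$. They allow us to restrict to positive $q\gtrsim Y$ of the form $q=gq'$, where $(q',h)=1$ and $g|h^\infty$ is fixed with $g\lesssim1$.

Define $\Gamma_q$ on $(0,\infty)\times(\Z/gh\Z)^\times$ by
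\[
\Gamma_q(1+q/z):=\overline{\Theta(z)}\Theta(z+q)\qquad\text{for units }z\in\G,
\]
and let it be zero at all other points. This is legitimate because $z\mapsto1+q/z$ is well defined and injective from units modulo $h$ to residues modulo $gh$. Substituting $w'=w+qQ$ gives
\[
\Sigma_q=\sum_{w\equiv w'\ (q')}\Xi(w)\overline{\Xi(w')}\,\Gamma_q(w'/w).
\]

Expand $\Gamma_q(v)=\sum_{\chi\ (gh)}\int\widehat\Gamma_q(\chi,t)\overline\chi(v)v^{-it}\,dt$. The function $\Gamma_q$ is bounded and supported where its real coordinate is $\asymp1$. Hence $\widehat\Gamma_q\ll1$ and $\sum_\chi\int|\widehat\Gamma_q|^2\ll1$. Its $j$th derivative is $O_j((Y^2/(q\Delta))^j)$. So, with error $O(X^{-10})$, we may truncate the expansion to $|t|\le T$ for some $1\le T\lesssim Y/\Delta$.

Put
\[
\mathcal F(\chi,t,x):=\frac1W\sum_w\Xi(w)\chi(w)w^{it}e(xw).
\]
Detecting the congruence modulo $q'$ by additive characters, we get
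\begin{equation}\label{fourier}
\frac1Y\sum_{q'}\ \sum_{q_0|q'}\ \sum_{\substack{a\ (q_0)\\(a,q_0)=1}}\ \sum_{\chi\ (gh)}\int_{-T}^T|\widehat\Gamma_{gq'}(\chi,t)|\,|\mathcal F(\chi,t,a/q_0)|^2\,dt\gtrsim1.
\end{equation}
On the other hand,
\[
\sum_{\substack{q_0\ll Y\\(q_0,h)=1}}\ \sum_{\substack{a\ (q_0)\\(a,q_0)=1}}\ \sum_{\chi\ (gh)}\int_{-T}^T|\mathcal F(\chi,t,a/q_0)|^2\,dt\ll1+\frac{Y^2g|h|T}W\ll1.
\]
This follows from orthogonality in $\chi$, Gallagher's lemma \cite{gallagher} in $t$, and the additive large sieve within each progression modulo $gh$.

Consequently the terms of \eqref{fourier} with $q_0>H$ contribute $O(1/H)$. By Cauchy--Schwarz, the other terms contribute $O(H^2\sup|\mathcal F|)$, the supremum being over those terms. A suitable $H\lesssim1$ now gives $\chi$, $|t|\le T$, $a$ and $q_0\lesssim1$ with $|\mathcal F(\chi,t,a/q_0)|\gtrsim1$.

\subsection{The contradiction}
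Put $q_1:=dgq_0\lesssim1$. By \eqref{Xi}, there is a $Q\asymp Q_*$ coprime to $h$ such that
\[
\sum_{w_0\ (q_1Q)}\Big|\sum_{w\equiv w_0\ (q_1Q)}\Theta(w/Q)\chi(w)w^{it}\Big|\gtrsim W.
\]
The inner sum vanishes unless $w_0/Q=n_0/m+(u,0)$ with $n_0/m\in\cX$ and $|u|\le\Delta$. Each $n_0/m$ modulo $q_1$ arises from $O(Q/M^2)$ classes $w_0$.

Along such a class we have $w/Q=n/m+(u,0)$ with $n\equiv n_0\ (q_1m)$, and $mw-Qn=hc$ for a constant integer $c$. If $\beta(n)\ne0$, then $n$ is a unit modulo $gh$, and
\[
\chi(m)\chi(w)=\chi(Qn)\,\chi\big(1+hc(Qn)^{-1}\big).
\]
The last factor depends only on $n$ modulo $g$, so it is constant along the class. Therefore
\[
\sum_{M<m\le2M}\ \sum_{n_0\ (q_1m)}\ \sup_{|u|\le\Delta}\Big|\sum_{n\equiv n_0\ (q_1m)}\overline{\beta(n)}\chi(n)(n+mu)^{it}\Big|\gtrsim MN.
\]
The derivative of $(1+mu/n)^{it}$ in $n$ is $\ll TM\Delta/N^2\lesssim1/N$. By partial summation, the same lower bound holds with the summand replaced by $\beta'(n):=\overline{\beta(n)}\chi(n)n^{it}1_{n\le x}$, for some fixed $x$. Cauchy--Schwarz and Parseval's identity then give
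\[
\sum_{q\le2q_1M}\frac1q\sum_{\substack{c\ (q)\\(c,q)=1}}\Big|\sum_n\beta'(n)e(cn/q)\Big|^2\gtrsim N^2,
\]
where reducing the fractions to lowest terms has cost a factor $O(L)$.

By the large sieve, the moduli $q>H$ contribute $O((q_1M+N/H)NX^{o(1)})$. Since $M\le NX^{-\sigma}$, there must be $q\lesssim1$ and $c$ with
\[
\Big|\sum_n\beta'(n)e(cn/q)\Big|\gtrsim N.
\]
When $\rho$ is small enough in terms of $\sigma$, this contradicts \eqref{unif}. Hence \eqref{goal} holds. This proves Proposition~\ref{typeII}, and with it Theorem~\ref{main}. \qed

\end{document}
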